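\documentclass{article}
\usepackage{amssymb,amsfonts,amsmath,geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Global regularity for the three-dimensional Euler and Navier--Stokes equations driven by rough paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the incompressible Euler and Navier--Stokes equations on the three-dimensional torus, perturbed by linear, energy conserving, first order operators with constant matrix coefficients. The driving signal is a fractional Brownian rough path with Hurst index $H\in(\frac14,\frac13)$ and at least four components. For generic coefficients, which may be arbitrarily small, every smooth initial velocity gives a global smooth solution almost surely. Its Sobolev norms have moments of all orders, uniformly in the viscosity. For positive viscosity, a single null set serves for all smooth data and forces. We also obtain uniqueness in a class of weak solutions, a Wong--Zakai theorem and a support theorem.
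\end{abstract}

\section{Introduction}

Rough path theory divides the study of a stochastic equation into a deterministic continuity theorem and a probabilistic statement about the driving signal \cite{Lyons}. Caruana and Friz \cite{CF} carried out this programme for linear partial differential equations with gradient noise, by conjugating the equation with the flow of the noise. In this way they could admit signals much rougher than Brownian motion, such as fractional Brownian motion with Hurst index $H>\frac14$. Rough gradient noise has since been introduced into fluid equations (cf.\ \cite{HLN}). It is natural to ask whether such a noise can improve these equations, and above all whether it can prevent singularities in three dimensions. Without noise, smooth solutions of the Euler equations can blow up \cite{OpenAI,ABC}.

Gradient noise was shown to regularize linear transport equations in \cite{FGP}. Flandoli and Luo \cite{FL} obtained global strong solutions of the Navier--Stokes equations with Brownian transport of the vorticity, and Agresti \cite{Agresti} has recently treated transport of the velocity. Jiao and Romito \cite{JR} delay blow-up for the Euler and Navier--Stokes equations with a non-local noise. These results hold with probability $1-\eps$, for a noise which is chosen in terms of $\eps$ and of the size of the data. Almost sure results are known for noise which is superlinear in the solution and does not conserve energy (cf.\ \cite{BMX}). For the Euler equations with Brownian transport noise, weak solutions remain non-unique \cite{HLP}.

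In this paper we prove that a fixed, arbitrarily weak, linear gradient noise prevents blow-up with probability one. The equations, posed on $\mathbb{T}^3=(\R/2\pi\mathbb{Z})^3$, are
\begin{equation}\label{main}
du+(u\cdot\nabla u-\nu\Delta u-f)\,dt+\nabla d\pi+\sum_{l=1}^d\sum_{j=1}^3A_l^j\,\partial_ju\,d\x^l_t=0,\qquad \operatorname{div}u=0,
\end{equation}
where $\nu\geq0$, $\x$ is a geometric rough path and the $A_l^j$ are constant real symmetric $3\times3$ matrices. The noise does not enter the energy balance, and on its own it preserves every Sobolev norm. If $A_l^j=V_l^jI$, it is a transport noise as in \cite{CF}, and a change of frame removes it. We show that this case is exceptional. Let $d\geq4$, let the coefficients lie outside a certain proper algebraic set, and let $\x$ be fractional Brownian motion with $\frac14<H<\frac13$. Then for all smooth $u(0)$ and $f$ and all $\nu\geq0$, the solution is almost surely global and smooth (Theorem \ref{Euler}). For $\nu>0$, almost every realization of the noise works for all data at once (Theorem \ref{NS}). In one admissible example, the components of $u$ along six fixed directions are transported by six independent signals (Remark \ref{example}).

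The reason is that the noise operators do not commute. A Fourier coefficient $\hat u(k)$ lies in a complex plane, on which the noise generates all of $SU(2)$. Since this group contains $-I$, a product of Fourier coefficients averages to zero as soon as one factor moves independently of the others. Two frequencies of size $N$ at distance $L$ behave independently after a time of order $L^{-2}N^{2-1/H}$. When $H<\frac13$ this is shorter than the advection time $N^{-1}$, even for neighbouring frequencies.

Some of the ideas that we use are known in other settings. Regularization by oscillation appears for rotating fluids in \cite{BMN}. Our pathwise criterion is a non-commutative form of the irregularity of Catellier and Gubinelli \cite{CG}, and we exploit it by Young integration, as Chouk and Gubinelli \cite{ChG} did for modulated dispersion. The fact that non-commuting vector fields amplify a fractional signal with $H<\frac12$ also underlies \cite{BG}.

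Section \ref{prelim} collects the results that we quote. Section \ref{rough} treats (\ref{main}) for a general rough path and introduces the condition on the coefficients. In Section \ref{fractional} we turn to fractional noise, first for the Navier--Stokes equations and then for the Euler equations.

\section{Preliminaries}\label{prelim}

We follow \cite{FV} for rough paths. Let $\mathcal{C}^p[0,T]$ be the Polish space of geometric $p$-rough paths over $\R^d$ started at the identity, that is, the closure in $p$-variation of the step-$[p]$ signatures of Lipschitz paths. The translation of $\x$ by an absolutely continuous path $h$ is written $\x+h$.

\begin{theorem}\label{ULT}
\begin{enumerate}
\item Translation is continuous from $\mathcal{C}^p\times W^{1,1}$ to $\mathcal{C}^p$, and extends the addition of paths.
\item For square matrices $M_1,\dots,M_d$, the equation $dU=\sum_lM_lU\,d\x^l$, $U_0=I$, has a unique solution, which depends continuously on $(\x,M)$ in the uniform topology.
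\item Let $B$ be a $d$-dimensional fractional Brownian motion with $3<1/H<p<4$. As the mesh tends to zero, the signatures of its piecewise linear interpolations converge in probability in $\mathcal{C}^p$. The limit $\mathbf{B}$ does not depend on the partitions, and its law has full support.
\end{enumerate}
\end{theorem}

\begin{proof}
Cf.\ \cite{CQ} and Chapters 9, 10 and 15 of \cite{FV}.
\end{proof}

For $H<\frac12$, a component $B^l$ and a compactly supported step function $\phi$, we have
\begin{equation}\label{Gagliardo}
\operatorname{Var}\int\phi\,dB^l=\frac{H(1-2H)}{2}\iint_{\R^2}|\phi(s)-\phi(t)|^2|s-t|^{2H-2}\,ds\,dt,
\end{equation}
because the two quadratic forms agree on indicators of intervals. We will combine this with the following case of \cite[Theorem 1]{CDP}.

\begin{theorem}\label{decoupling}
Let $X_1,\dots,X_n$ be jointly Gaussian centred vectors whose joint covariance matrix is at most twice its block diagonal part. Then $\mathbb{P}(X_j\in F_j\text{ for all }j)\leq\prod_j\mathbb{P}(X_j\in F_j)^{1/2}$ for all Borel sets $F_j$.
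\end{theorem}

Let $\HH^m$ be the Sobolev space of order $m$ of real, divergence free, mean zero vector fields on $\mathbb{T}^3$, and let $\HH^\infty=\bigcap_m\HH^m$. We write $\|\cdot\|_q$ for the norm of $L^q(\mathbb{T}^3)$ with normalized measure, and $Q(u,w)$ for the Leray projection of $\sum_j\partial_j(u^jw)$.

The letters $N,M,K$ denote elements of $\{1,2,4,\dots\}$. Take a smooth radially non-increasing function $\varphi$ which equals $1$ on $\{|\xi|\leq1\}$ and $0$ on $\{|\xi|\geq2\}$. Let $\Delta_N$ have symbol $\varphi(k/N)-\varphi(2k/N)$, and put $u_N=\Delta_Nu$ and $u_{\geq N}=\sum_{N'\geq N}u_{N'}$. An element of $\HH^0$ has \emph{frequency $N$} if its spectrum lies in $\{N/2\leq|k|\leq2N\}$.

A \emph{triad} is a triple of non-zero $k_j\in\mathbb{Z}^3$ with $k_1+k_2+k_3=0$. If $k_1$ is the longest, the parallelogram identity gives
\begin{equation}\label{isolated}
|k_1\pm k_j|\geq\min_i|k_i|,\qquad j=2,3.
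\end{equation}
A \emph{block} is a dyadic triple $(N_1,N_2,N_3)$ for which there is a triad with $N_j/2\leq|k_j|\leq2N_j$. We always denote its smallest entry by $M$ and its largest by $K$. The two largest entries are at least $K/8$, so there are $O(\log2K)$ blocks for each $K$. If $z_j$ has frequency $N_j$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{convolution}
\sum_{\text{triads}}|\hat z_1(k_1)||\hat z_2(k_2)||\hat z_3(k_3)|\leq CM^{3/2}\|z_1\|_2\|z_2\|_2\|z_3\|_2.
\end{equation}

\section{Rough Euler and Navier--Stokes equations}\label{rough}

For $\xi\in\R^3\setminus\{0\}$, let $P_\xi$ be the orthogonal projection onto $\xi^\perp$, let $E_\xi\subset\mathbb{C}^3$ be the complexification of $\xi^\perp$, and set
\[
A_l(\xi)=\sum_j\xi_jA_l^j,\qquad a_l(\xi)=P_\xi A_l(\xi)P_\xi,\qquad a_l(0)=0.
\]
Let $U_{s,t}(\xi)=U^{\x}_{s,t}(\xi)$ solve
\[
dU_{s,t}(\xi)=-i\sum_la_l(\xi)U_{s,t}(\xi)\,d\x^l_t,\qquad U_{s,s}(\xi)=I.
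\]
This matrix is unitary, fixes $\xi$, preserves $E_\xi$ and satisfies $U_{s,t}(-\xi)=\overline{U_{s,t}(\xi)}$. As Fourier multipliers, the $U_{s,t}$ form a strongly continuous family of isometries of each $\HH^m$, which solves the noise part of (\ref{main}). We write $U_t=U_{0,t}$ and, as in \cite{CF}, use this flow to transform the equation. Throughout the paper, $u_0\in\HH^\infty$ and $f\in C([0,T];\HH^\infty)$.

\begin{definition}
A weakly continuous path $u:[0,T]\to\HH^0$ is a weak solution of (\ref{main}) if $v(t)=U_t^{-1}u(t)$ satisfies
\begin{equation}\label{transformed}
\partial_tv=\nu\Delta v-U_t^{-1}Q(U_tv,U_tv)+U_t^{-1}f,\qquad v(0)=u_0,
\end{equation}
in the sense of distributions. It is a smooth solution if in addition $u\in C([0,T];\HH^\infty)$.
\end{definition}

For a Lipschitz signal this is the usual notion. The Galerkin approximation $u^R$ is obtained by projecting (\ref{transformed}) onto the modes $|k|\leq R$.

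\begin{proposition}\label{local}
Let $\x\in\mathcal{C}^p[0,T]$ and $\nu\geq0$.
\begin{enumerate}
\item There is a unique maximal smooth solution $u$. It exists on $[0,T]$ unless its $\HH^3$ norm is unbounded. Both $\|u(t)\|_2$ and $\|u^R(t)\|_2$ are at most $\|u_0\|_2+\int_0^T\|f\|_2\,dt$.
\item On every compact interval of existence, $u^R\to u$ uniformly in each $\HH^m$.
\item The set of $(\x,\nu)$ for which $u$ exists on $[0,T]$ is open in $\mathcal{C}^p\times[0,\infty)$. On this set, $(\x,\nu)\mapsto u\in C([0,T];\HH^\infty)$ is continuous.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\langle Q(z,w),w\rangle=0$ and, for integers $m\geq3$, the classical inequalities
\begin{gather*}
\|Q(z,w)\|_{\HH^m}\leq C\|z\|_{\HH^m}\|w\|_{\HH^{m+1}},\qquad
|\langle Q(z,w),w\rangle_{\HH^m}|\leq C\|z\|_{\HH^m}\|w\|_{\HH^m}^2,\\
|\langle Q(w,w),w\rangle_{\HH^m}|\leq C\|w\|_{\HH^3}\|w\|_{\HH^m}^2.
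\end{gather*}
They are unchanged by conjugation with $U_t$. The first assertion therefore follows from the usual Galerkin argument (cf.\ \cite{Kato}) applied to (\ref{transformed}).

If $(\x^n,\nu_n)\to(\x,\nu)$, Theorem \ref{ULT} shows that $U_t^{\x^n}$ and its inverse converge strongly, uniformly in $t$. Hence $v$ solves the $n$-th equation up to an error $e_n$ which tends to zero in $C([0,T];\HH^m)$. The difference $z=v^n-v$ satisfies
\[
\frac{d}{dt}\|z\|_{\HH^m}\leq C\big(\|v\|_{\HH^{m+1}}+\|z\|_{\HH^m}\big)\|z\|_{\HH^m}+\|e_n\|_{\HH^m},
\]
which proves the third assertion. The second follows in the same way, by comparing $v^R$ with the projection of $v$.
\end{proof}

In particular, a smooth solution is the limit of the classical solutions driven by any Lipschitz paths whose signatures converge to $\x$ in $\mathcal{C}^p$.

\subsection{Irregular signals ($\nu>0$)}

For a triad $k=(k_1,k_2,k_3)$, consider the operator
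\[
\Phi_{s,t}(k)=\int_s^tU_\tau(k_1)\otimes U_\tau(k_2)\otimes U_\tau(k_3)\,d\tau\qquad\text{on }E_{k_1}\otimes E_{k_2}\otimes E_{k_3}.
\]

\begin{theorem}\label{pathwise}
Let $\x\in\mathcal{C}^p[0,T]$ and $\nu>0$. Assume that there are $\gamma\in(\frac12,1)$ and $C<\infty$ such that, for all triads and all $0\leq s<t\leq T$,
\begin{equation}\label{irregular}
\|\Phi_{s,t}(k)\|\leq C|t-s|^\gamma\big(\min_j|k_j|\big)^{-3/2}.
\end{equation}
Then (\ref{main}) has a smooth solution on $[0,T]$ for all smooth $u_0$ and $f$.
\end{theorem}

\begin{proof}
Let the smooth solution exist on $[0,T']$, and let $[\,\cdot\,]_\gamma$ be the H\"older seminorm of $L^2$-valued paths on this interval. For a large dyadic number $N_0$, put
\[
\lambda_N=\max(N,N_0)^2,\qquad n_N=\sup_{t\leq T'}\|v_N(t)\|_2+\lambda_N^{-\gamma}[v_N]_\gamma,\qquad
\mathcal{N}=\sup_N(\lambda_N/N_0^2)^2n_N.
\]
Constants will not depend on $N_0$ or $T'$. Define
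\[
I_N(s,t)=\int_s^tU_\tau^{-1}\Delta_NQ(u,u)\,d\tau,\qquad
J_N=\sup_{0<t-s\leq1/\lambda_N}\frac{\|I_N(s,t)\|_2}{(\lambda_N|t-s|)^\gamma},
\]
and split $I_N$ into the contributions of the blocks $(N_1,N_2,N)$.

For fixed $z_1,z_2$ of frequencies $N_1,N_2$, (\ref{convolution}) and (\ref{irregular}) give
\[
\Big\|\int_s^tU_\tau^{-1}\Delta_NQ(U_\tau z_1,U_\tau z_2)\,d\tau\Big\|_2\leq CK|t-s|^\gamma\|z_1\|_2\|z_2\|_2.
\]
Since $2\gamma>1$, Young's estimate \cite{Young} shows that freezing $v_{N_1}$ and $v_{N_2}$ at time $s$ changes the contribution of the block by at most
\[
CK|t-s|^{2\gamma}\big([v_{N_1}]_\gamma\sup\|v_{N_2}\|_2+[v_{N_2}]_\gamma\sup\|v_{N_1}\|_2\big).
\]
For $t-s\leq1/\lambda_K$, the contribution is therefore at most $CK|t-s|^\gamma n_{N_1}n_{N_2}$. We divide an interval of length at most $1/\lambda_N$ into $\lambda_K/\lambda_N$ equal parts and obtain
\[
J_N\leq C\sum_{\text{blocks}}K\lambda_K^{-\gamma}\frac{\lambda_K}{\lambda_N}\,n_{N_1}n_{N_2}.
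\]
One of $N_1,N_2$ is at least $K/8$, so $n_{N_1}n_{N_2}\leq C\mathcal{N}^2(\lambda_K/N_0^2)^{-2}$. Thus
\[
(\lambda_N/N_0^2)^2J_N\leq C\eta\,\mathcal{N}^2,\qquad\eta=\sum_KK\lambda_K^{-\gamma}\log2K\leq CN_0^{1-2\gamma}\log2N_0.
\]

Next we bound $n_N$. For $N\leq N_0$, the energy bounds $\sup\|v_N\|_2$. For $N>N_0$ we use Duhamel's formula. On an interval $[a,b]\subset[0,t]$ of length at most $N^{-2}$, integration by parts gives
\[
\Big\|\int_a^be^{\nu(t-\tau)\Delta}\,d_\tau I_N(a,\tau)\Big\|_2\leq Ce^{-\nu N^2(t-b)/4}J_N.
\]
Summing a geometric series, we get $\sup\|v_N\|_2\leq C(\|\Delta_Nu_0\|_2+\sup\|f_N\|_2+J_N)$. For every $N$, we use the equation when $t-s\leq1/\lambda_N$ and the triangle inequality otherwise, to get
\[
\lambda_N^{-\gamma}[v_N]_\gamma\leq C(\sup\|v_N\|_2+\sup\|f_N\|_2+J_N).
\]

Altogether, $\mathcal{N}\leq C_1+C_2\eta\,\mathcal{N}^2$. Since $v\in C^1([0,T'];\HH^\infty)$, the quantity $\mathcal{N}$ is continuous in $T'$, and we may suppose that its limit as $T'\to0$ is at most $C_1$. Choose $N_0$ so that $4C_1C_2\eta<1$. Then $\mathcal{N}$ never reaches $2C_1$, and the $\HH^3$ norm stays bounded.
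\end{proof}

\subsection{Non-degenerate coefficients}

Let $a_l^0(\xi)=a_l(\xi)-\frac12(\tr a_l(\xi))P_\xi$ be the traceless part of $a_l(\xi)$, and let $G(\xi)$ be the $d\times d$ matrix with entries $\tr(a_l^0(\xi)a_{l'}^0(\xi))$. Its rank is at most two.

\begin{condition}[Non-degeneracy]\label{cond}
For all non-zero $\xi,\eta\in\R^3$,
\begin{enumerate}
\item $G(\xi)$ has rank two;
\item $G(\xi)=G(\eta)$ only if $\eta=\pm\xi$;
\item the directional derivative $\partial_\eta G(\xi)$ is not zero.
\end{enumerate}
\end{condition}

\begin{proposition}\label{generic}
If $d\geq4$, Condition \ref{cond} holds for all $A=(A_l^j)$ outside a proper algebraic subset of $\R^{18d}$.
\end{proposition}

\begin{proof}
Choose, locally and smoothly in $\xi$, an orthonormal basis of the traceless symmetric operators on $\xi^\perp$. The coordinates of the $a_l^0(\xi)$ form a $2\times d$ matrix $z(\xi)$, and $G=z^Tz$. If $\xi$ and $\eta$ are not parallel, $A_l(\xi)$ and $A_l(\eta)$ can be prescribed independently. Hence the linear maps $A\mapsto(z(\xi),z(\eta))$ and $A\mapsto(z(\xi),\partial_\eta z(\xi))$ are onto.

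By homogeneity we take $|\xi|=1$. For fixed $\xi$, the first requirement fails in codimension $d-1>2$. Suppose that it holds. For parallel $\xi,\eta$, the other two follow from $G(\lambda\xi)=\lambda^2G(\xi)$. Otherwise, the second fails only if $z(\eta)=Oz(\xi)$ with $O\in O(2)$, and the third only if $\partial_\eta z(\xi)=\Omega z(\xi)$ with $\Omega$ antisymmetric. Each of these has codimension at least $2d-1>5$, while $(\xi,\eta)$ ranges over a set of dimension five. The exceptional coefficients thus form a semialgebraic set of dimension less than $18d$.
\end{proof}

\begin{remark}\label{example}
The condition is preserved when $A_l^j$ is replaced by $V_l^jI+\sigma A_l^j$ with $\sigma\neq0$. It therefore holds for arbitrarily small perturbations of any constant transport noise with $d\geq4$. It also holds for a family of operators whenever it holds for some family of their linear combinations. Hence it holds for every family which spans all $18$ dimensions. An example is the noise
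\[
\sigma\sum_{n=1}^6e_n\,\big(\nabla(e_n\cdot u)\cdot dx^{(n)}_t\big),
\]
where $e_1,\dots,e_6$ are the coordinate vectors and their pairwise sums, and each $x^{(n)}$ has three components.
\end{remark}

From now on we assume Condition \ref{cond}. Let $\mathcal{L}$ be the space of \emph{loops}, that is, absolutely continuous $h:[0,1]\to\R^d$ with $h(0)=h(1)=0$, normed by $\|\dot h\|_{L^1}$. In the rest of this section, $U^{\x}$ stands for $U^{\x}_{0,1}$. The determinant of $U^{\x}(\xi)$ is $\exp(-i\sum_l\tr a_l(\xi)\,x^l_{0,1})$, and adding a loop does not change it. In particular, $U^h(\xi)\in SU(E_\xi)$ for $h\in\mathcal{L}$, where elements of $SU(E_\xi)$ act as the identity on $\xi$. With the Hilbert--Schmidt norm, put
\[
\chi_h(\xi)=|U^h(\xi)-I|^2=4-2\tr_{E_\xi}U^h(\xi)\in[0,8].
\]

\begin{lemma}\label{loops}
Let $\xi\neq0$.
\begin{enumerate}
\item Every element of $SU(E_\xi)$ equals $U^h(\xi)$ for some loop $h$.
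\item If $\xi'\in\R^3\setminus\{\pm\xi\}$, there is a loop for which $\chi_h(\xi)$ and $\chi_h(\xi')$ are distinct and less than $4$.
\item If $\eta\neq0$, there is a loop with $\partial_\eta\chi_h(\xi)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may suppose that $a_1^0(\xi)$ and $a_2^0(\xi)$ are linearly independent. Then $ia_1^0(\xi)$ and $ia_2^0(\xi)$ generate the Lie algebra of $SU(E_\xi)$. So every element of this group is, up to a scalar on $E_\xi$, the flow of a piecewise linear path. Every element of $SU(2)$ is a commutator, and the commutator of two paths is a loop. This proves the first assertion.

Let $c=[a_1,a_2]$, so that $c(\xi)\neq0$. For $y\in\R^d$ let $a=\sum y_la_l$. An antisymmetric operator on a plane anticommutes with the traceless symmetric ones, and so $|[a,c]|^2=2|c|^2\,y\cdot Gy$. The commutator of segments of length $t$ in the first two coordinate directions, and its further commutator with the segment $ty$, are loops for which
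\[
\chi_h=t^4|c|^2+O(t^5)\qquad\text{and}\qquad\chi_h=2t^6|c|^2\,y\cdot Gy+O(t^7)
\]
respectively. These expansions hold at every point, and in $C^1$ near $\xi$. If the second assertion failed, we would have $|c(\xi')|=|c(\xi)|\neq0$ and then $G(\xi')=G(\xi)$. If the third failed, we would have $\partial_\eta|c|^2(\xi)=0$ and then $\partial_\eta G(\xi)=0$. Both contradict Condition \ref{cond}.
\end{proof}

The next result is the main step. It says that adding a random loop to an arbitrary rough path produces a spectral gap, which is quadratic in the distance from one frequency to the others.

\begin{proposition}\label{gap}
Let $n\geq2$, let $\mathcal{K}\subset\mathcal{C}^p[0,1]$ be compact, and let $Z$ be a random loop whose law has full support in $\mathcal{L}$. There is $c>0$ such that
\[
\Big\|\E\bigotimes_{j=1}^nU^{\x+Z}(\xi_j)\Big\|\leq1-c\delta^2\quad\text{on }\bigotimes_{j=1}^nE_{\xi_j},\qquad\delta=\min_{j\geq2,\ \pm}|\xi_1\pm\xi_j|,
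\]
whenever $\x\in\mathcal{K}$, $0<|\xi_j|\leq2$ for all $j$, and $|\xi_1|\geq\frac12$.
\end{proposition}

\begin{proof}
Suppose not. Then there are sequences $\x^m$, $\xi_j^m$, $\delta_m>0$ and unit vectors $\psi_m$ such that, with the notation $\rho_m(g)=\bigotimes_jg(\xi_j^m)$ and $\bar\psi_m=\E\rho_m(U^{\x^m+Z})\psi_m$,
\[
\eps_m^2:=\E\big|\rho_m(U^{\x^m+Z})\psi_m-\bar\psi_m\big|^2=1-|\bar\psi_m|^2=o(\delta_m^2).
\]
Along a subsequence, $\x^m\to\x$, $\xi_j^m\to\xi_j$, $E_{\xi_j^m}\to E_j$ and $\psi_m\to\psi\in\bigotimes E_j$. Let $\Gamma$ be the stabilizer of $\psi$ in $\prod_jSU(E_j)$. We will prove that $(-I,I,\dots,I)\in\Gamma$, which is absurd since $|\psi|=1$.

We first claim that for each loop $h$ there are functions $g_m$, with $g_m(\xi)\in SU(E_\xi)$ and $g_m(-\xi)=\overline{g_m(\xi)}$, such that
\begin{equation}\label{almost}
g_m\to U^h,\qquad|\rho_m(g_m)\psi_m-\psi_m|=o(\delta_m).
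\end{equation}
Here convergence is locally uniform on $\R^3$, and locally $C^1$ away from the origin. The map $\x\mapsto U^{\x}$ is continuous for this topology, by Theorem \ref{ULT} applied to the linear equation for $(U,\partial_\xi U)$. Let $S_m$ be the set of loops $h'$ with
\[
|\rho_m(U^{\x^m+h'})\psi_m-\bar\psi_m|\leq(\eps_m\delta_m)^{1/2}.
\]
By Chebyshev's inequality $\mathbb{P}(Z\in S_m)\to1$, so $S_m$ meets any given non-empty open set for large $m$. Put $h^\lambda(t)=h(\min(t/\lambda,1))$. The $p$-variation of $\x$ on $[0,\lambda]$ tends to zero with $\lambda$. After reparametrizing this interval, we see that $U^{\x+h^\lambda}\to U^{\x}U^h$. A diagonal argument now gives $h_m,h_m'\in S_m$, close to $h^{\lambda_m}$ and to $0$ respectively, such that
\[
g_m:=(U^{\x^m+h_m'})^{-1}U^{\x^m+h_m}\to U^h.
\]
By unitarity, $\rho_m(g_m)$ moves $\psi_m$ by at most $2(\eps_m\delta_m)^{1/2}$. This proves (\ref{almost}).

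It follows that $(U^h(\xi_j))_j\in\Gamma$ for every loop. By Lemma \ref{loops}, $\Gamma$ projects onto $SU(E_1)$. Therefore
\[
\Gamma_j=\{g_1:g\in\Gamma,\ g_j=I\},\qquad j\geq2,
\]
is a closed normal subgroup of $SU(E_1)$. It is either the whole group or contained in $\{\pm I\}$, and we now exclude the second possibility.

Suppose that $\xi_j\neq\pm\xi_1$ and $\Gamma_j\subset\{\pm I\}$. Then $g_j\mapsto\pm g_1$ is a continuous homomorphism from a closed subgroup of $SU(E_j)$ onto $SU(E_1)/\{\pm I\}$. By dimension, this subgroup is all of $SU(E_j)$. Every automorphism of $\mathfrak{su}(2)$ is inner, so $|\tr_{E_1}g_1|=|\tr_{E_j}g_j|$ on $\Gamma$. This contradicts the second part of Lemma \ref{loops}.

Suppose next that $\xi_j=\xi_1$. We may assume that the directions of $\xi_j^m-\xi_1^m$ converge to a unit vector $\eta$. Choose $h$ with $\partial_\eta\chi_h(\xi_1)\neq0$, and take $g_m$ as in (\ref{almost}). Since $0<\chi_h(\xi_1)<8$, the matrix $U^h(\xi_1)$ has three distinct eigenvalues. The spectral projections of $g_m(\xi_1^m)$ and $g_m(\xi_j^m)$ thus have the same limits. Write their eigenvalues as $1,e^{\pm i\vartheta_m}$ and $1,e^{\pm i\vartheta_m'}$, with angles in $(0,\pi)$. The $C^1$ convergence gives
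\[
c'\delta_m\leq c'|\xi_j^m-\xi_1^m|\leq|\vartheta_m-\vartheta_m'|\to0
\]
for some $c'>0$. Let $r_m$ be the integer part of $\pi/(2|\vartheta_m-\vartheta_m'|)$. As $r_m=O(1/\delta_m)$, the operator $\rho_m(g_m^{r_m})$ moves $\psi_m$ by $o(1)$. A limit point $g$ of $(g_m(\xi_i^m)^{r_m})_i$ therefore belongs to $\Gamma$, and $g_1g_j^{-1}$ has eigenvalues $\pm i$ on $E_1$. Some loop gives an element $g'\in\Gamma$ with $g_1'=g_j'=g_j^{-1}$. Considering $gg'$, we find $g_1g_j^{-1}\in\Gamma_j$, so $\Gamma_j$ is not contained in $\{\pm I\}$. If $\xi_j=-\xi_1$, the same argument applies with $-\xi_j^m$ and $\overline{g_j}$ in place of $\xi_j^m$ and $g_j$.

Thus $\Gamma_j=SU(E_1)$ for all $j\geq2$. We finish with the commutator argument of the Goursat--Ribet lemma (cf.\ \cite{Ribet}). If $g\in\Gamma$ is trivial on a set of coordinates $J$ and $g'\in\Gamma$ is trivial on $J'$, their commutator is trivial on $J\cup J'$. Every element of $SU(E_1)$ is a commutator, so by induction $\Gamma$ contains $SU(E_1)\times\{I\}\times\dots\times\{I\}$.
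\end{proof}

\section{SPDEs with fractional noise}\label{fractional}

We now take $\x=\mathbf{B}$, the lift of a fractional Brownian motion $B$ with completed natural filtration $(\mathcal{F}_t)$, and suppose that
\[
\frac14<H<\frac13,\qquad\frac1H<p<4,\qquad\kappa:=\frac1H-3\in(0,1).
\]
All times lie in a fixed interval $[0,T]$. We write $|X|_r$ for the norm of $L^r(\Omega)$, and $\|w\|_{r,q}$ for that of $L^r(\Omega;L^q(\mathbb{T}^3))$. The symbol $O(N^{-\infty})$ denotes a quantity which decays faster than every power of $N$.

To deal with the memory of $B$, we write it on each scale as a background path plus independent loops, and we reveal the whole background at time zero.

\begin{proposition}\label{mixing}
For each $N$ there is a filtration $\G^N_t\supset\mathcal{F}_t$, on an extension of the probability space, with the following property. Given $n\geq2$ and $\eps>0$, there are random variables $\zeta_N\in[0,1]$ with $\E\zeta_N=O(N^{-\infty})$ such that
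\[
\Big\|\E\Big[\bigotimes_{j=1}^nU_{s,t}(k_j)\,\Big|\,\G_s^N\Big]\Big\|\leq\zeta_N\qquad\text{on }\bigotimes_{j=1}^nE_{k_j},
\]
provided that, for some $0<L\leq N$,
\begin{enumerate}
\item $0<|k_j|\leq2N$ for all $j$, $|k_1|\geq N/2$, and $|k_1\pm k_j|\geq L/2$ for $j\geq2$;
\item $t-s\geq N^{\eps-1-\kappa}L^{-2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The process $X_t=NB_{tN^{-1/H}}$ is a fractional Brownian motion, and
\[
U_{s,t}(k)=U^{\mathbf{X}}_{sN^{1/H},\,tN^{1/H}}(k/N).
\]
Let $W$ be a $d$-dimensional Brownian motion, and define a random loop by $\dot Z=c_0(W-\int_0^1W\,dt)$. It has full support in $\mathcal{L}$. Let $Z_j$ be independent copies, placed on the intervals $[j,j+1]$, $j\geq0$. For a step function $\phi$,
\[
\operatorname{Var}\int\phi\,dZ_j^l\leq Cc_0^2\iint_{[j,j+1]^2}|\phi(s)-\phi(t)|^2\,ds\,dt.
\]
By (\ref{Gagliardo}), if $c_0>0$ is small, the covariance of $\sum_jZ_j$ is dominated by that of $X$. On an extension of the probability space we can therefore write $X=\tilde X+\sum_jZ_j$, where $\tilde X$ is a continuous Gaussian process independent of the $Z_j$.

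Let $\mathbf{X}_j\in\mathcal{C}^p[0,1]$ be the piece of $\mathbf{X}$ over $[j,j+1]$, and put $\tilde{\mathbf{X}}_j=\mathbf{X}_j-Z_j$. The piecewise linear interpolations of $Z_j$ converge in $W^{1,1}$. By Theorem \ref{ULT}, $\tilde{\mathbf{X}}_j$ is then the limit of the signatures of the interpolations of $\tilde X$, and so it is a function of $\tilde X$. Let $\G_t^N$ be the completed $\sigma$-algebra generated by $\tilde X$ and the $Z_j$ with $j<tN^{1/H}$.

Choose compact sets $\mathcal{K}_0\subset\mathcal{C}^p[0,1]$ and $\mathcal{K}_1\subset\mathcal{L}$ which contain $\mathbf{X}_j$ and $Z_j$, respectively, with probability at least $1-2^{-8}$. Call $j$ \emph{good} if $\tilde{\mathbf{X}}_j$ lies in the compact set
\[
\mathcal{K}=\{\x-h:\x\in\mathcal{K}_0,\ h\in\mathcal{K}_1\}.
\]
If step functions $\phi_j$ live on disjoint intervals, at most two terms of $\sum_j(\phi_j(s)-\phi_j(t))$ are non-zero. So (\ref{Gagliardo}) shows that the increments of $X$ within the intervals $[j,j+1]$ satisfy the hypothesis of Theorem \ref{decoupling}. By approximation with cylinder events, its conclusion applies to the events $\{\mathbf{X}_j\notin\mathcal{K}_0\}$. If none of $m$ given indices is good, then either $\mathbf{X}_j\notin\mathcal{K}_0$ for at least half of them, or $Z_j\notin\mathcal{K}_1$ for at least half of them. This has probability at most
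\[
2^m(2^{-2m}+2^{-4m})\leq2^{1-m}.
\]
Hence, outside an event of probability $O(N^{-\infty})$, any $\lceil N^{\eps/2}\rceil$ consecutive indices in $[0,TN^{1/H}]$ include a good one.

We factor $U_{s,t}$ over the unit intervals of the rescaled time. Given $\G_s^N$ the factors are independent, so the conditional expectation is a product of contractions. By Proposition \ref{gap}, each complete good interval contributes a factor of norm at most $1-c(L/N)^2$. There are at least $N^\eps(N/L)^2-2$ complete intervals. For large $N$, and outside the exceptional event, at least $cN^{\eps/2}(N/L)^2$ of them are good. We take $\zeta_N=\exp(-c'N^{\eps/2})$ in this case, and $\zeta_N=1$ otherwise.
\end{proof}

Note that $|\zeta_N^a|_r=O(N^{-\infty})$ for all $a>0$ and $r<\infty$. The following elementary lemma, in the spirit of stochastic sewing \cite{Le}, turns small conditional expectations into small time integrals.

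\begin{lemma}\label{averaging}
Let $F$ be a bounded continuous process with values in a Euclidean space, adapted to a filtration $(\G_t)$, and let $r\geq2$ and $\ell>0$. Assume that $|F(t)|_r\leq y$ for all $t$, and that $|\E[F(t)|\G_{t-\ell}]|_r\leq y'$ for $t\geq\ell$. Then
\[
\Big|\int_s^tF\,d\tau\Big|_r\leq C_r\big(y\sqrt{\ell(t-s)}+y'(t-s)\big).
\]
\end{lemma}

\begin{proof}
The case $t-s\leq\ell$ is trivial. Otherwise write the integral as $\int_0^\ell\sum_jF(s+a+j\ell)\,da$, where the sum has at most $2(t-s)/\ell$ terms. From each term except the first, subtract its conditional expectation given $\G_{s+a+(j-1)\ell}$. What remains is a sequence of martingale differences. We apply Burkholder's inequality and then integrate in $a$.
\end{proof}

\subsection{The Navier--Stokes equations}

\begin{theorem}\label{NS}
Let $\frac14<H<\frac13$ and assume Condition \ref{cond}. There is an event of probability one on which the following holds. For every $T>0$, $\nu>0$, $u_0\in\HH^\infty$ and $f\in C([0,T];\HH^\infty)$, equation (\ref{main}) with $\x=\mathbf{B}$ has a unique smooth solution on $[0,T]$.
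\end{theorem}

\begin{proof}
It suffices to verify (\ref{irregular}) almost surely for each integer $T$. Given a triad, let $L=\min|k_j|$ and choose $K$ with $K/2<\max|k_j|\leq K$. Put $\eps=\kappa/36$ and $\ell=K^{\eps-1-\kappa}L^{-2}$, so that $\ell\geq K^{-4}$. By (\ref{isolated}) and Proposition \ref{mixing}, Lemma \ref{averaging} applies to $F(t)=\bigotimes_jU_t(k_j)$ and the filtration $\G^K$, with $y=C$ and $y'=O(K^{-\infty})$. Hence
\[
|\Phi_{s,t}(k)|_r\leq C\min\big(t-s,\sqrt{\ell(t-s)}\big)\leq C\ell^{1/2-2\eps}(t-s)^{1/2+2\eps}.
\]
Moreover $L^{3/2}\ell^{1/2-2\eps}\leq K^{9\eps-\kappa/2}=K^{-\kappa/4}$. For $\gamma=\frac12+\eps$ and $r>1/\eps$, Kolmogorov's criterion gives
\[
\E\Big(L^{3/2}\sup_{s<t}\frac{\|\Phi_{s,t}(k)\|}{|t-s|^\gamma}\Big)^r\leq CK^{-r\kappa/4}\leq CK^{-9}.
\]
There are $O(K^6)$ triads for each $K$. The sum over all triads is therefore finite, and (\ref{irregular}) follows.
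\end{proof}

\subsection{The Euler equations}

Without viscosity we cannot afford the factor $M^{3/2}$ in (\ref{convolution}). We remove it by showing that the noise spreads out any field which does not anticipate it. The next lemma plays the part of Khintchine's inequality for random Fourier series.

\begin{lemma}\label{dispersion}
Let $w$ be an $\mathcal{F}_s$-measurable field of frequency $N$, and let $t>s$. For $r\geq2$ and $\eps>0$,
\[
\|U_{s,t}w\|_{r,\infty}\leq CN^\eps\big(1+(N^{1+\kappa}(t-s))^{-3/4}\big)\|w\|_{r,2}+O(N^{-\infty})\|w\|_{\infty,2}.
\]
\end{lemma}

\begin{proof}
Let $L=N^{\eps/3}(1+(N^{1+\kappa}(t-s))^{-1/2})$. If $L>N$, the claim follows from Bernstein's inequality. Otherwise take an even integer $n\geq\max(r,6/\eps)$. For any $x\in\mathbb{T}^3$ and any component $i$,
\[
\E\big[(U_{s,t}w)_i(x)^n\,\big|\,\G_s^N\big]\leq\sum_{k_1,\dots,k_n}\Big\|\E\Big[\bigotimes_jU_{s,t}(k_j)\,\Big|\,\G_s^N\Big]\Big\|\prod_j|\hat w(k_j)|.
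\]
Join two distinct indices $j,j'$ if $|k_j-k_{j'}|<L$ or $|k_j+k_{j'}|<L$. By Proposition \ref{mixing}, the terms whose graph has an isolated vertex contribute at most $C\zeta_NN^{3n/2}\|w\|_2^n$.

For the other terms we bound the operator norm by one. Tile $\R^3$ by cubes $D$ of side $L$, and let $D^*$ be the $nL$-neighbourhood of $D\cup(-D)$. The frequencies in a connected component of the graph all lie in one $D^*$. These sets have bounded overlap, so a component with $m\geq2$ vertices contributes at most
\[
\sum_D\Big(\sum_{k\in D^*}|\hat w(k)|\Big)^m\leq CL^{3m/2}\sum_D\Big(\sum_{k\in D^*}|\hat w(k)|^2\Big)^{m/2}\leq CL^{3m/2}\|w\|_2^m.
\]
Multiplying over the components, summing over the graphs and integrating in $x$, we get
\[
\E\big[\|U_{s,t}w\|_n^n\,\big|\,\G_s^N\big]^{1/n}\leq C\big(L^{3/2}+\zeta_N^{1/n}N^{3/2}\big)\|w\|_2.
\]
The result follows from the conditional Jensen inequality and Bernstein's inequality $\|U_{s,t}w\|_\infty\leq CN^{3/n}\|U_{s,t}w\|_n$.
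\end{proof}

In the next two statements, $u$ is either a Galerkin approximation or an $(\mathcal{F}_t)$-adapted weak solution. The data are deterministic, and we assume that $\|u(t)\|_2\leq\mathcal{E}$ for a deterministic constant $\mathcal{E}$. Constants may depend on $\mathcal{E}$ and on the data, but not on $\nu\geq0$ or on the truncation.

Put $S_{s,t}=e^{\nu(t-s)\Delta}U_{s,t}$ and $g=f-Q(u,u)$, projected onto $|k|\leq R$ in the Galerkin case. Then
\begin{equation}\label{Duhamel}
u_N(t)=S_{s,t}u_N(s)+\int_s^tS_{\tau,t}g_N(\tau)\,d\tau.
\end{equation}
The field $u'=u-u_{\geq N/8}$ satisfies $\|u'\|_\infty\leq C\|u\|_\infty$ and $\Delta_N(u'\otimes u')=0$. Together with Bernstein's inequality, this gives
\begin{equation}\label{g}
\|g_N\|_2\leq\|f_N\|_2+CN\min\big(N^{3/2},\ \|u\|_\infty\|u_{\geq N/8}\|_2\big).
\end{equation}

\begin{lemma}\label{sup}
For $r\geq2$, $\eps>0$ and $s\leq t$,
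\[
\|S_{s,t}u_N(s)\|_{r,\infty}\leq CN^\eps\sup_\tau\big(\|u_N(\tau)\|_{r,2}+N^{-1-\kappa}\|g_N(\tau)\|_{r,2}\big)+O(N^{-\infty}).
\]
\end{lemma}

\begin{proof}
Let $s_0=\max(s-N^{-1-\kappa},0)$. By (\ref{Duhamel}),
\[
S_{s,t}u_N(s)=S_{s_0,t}u_N(s_0)+\int_{s_0}^sS_{\tau,t}g_N(\tau)\,d\tau.
\]
If $s_0=0$, the first term is $O(N^{-\infty})$ because $u_0$ is smooth. Otherwise $t-s_0\geq N^{-1-\kappa}$ and we apply Lemma \ref{dispersion}, absorbing the heat operator into $w$. We apply the same lemma to the integrand. Here $\|g_N\|_{\infty,2}\leq CN^{5/2}$ by (\ref{g}), and
\[
\int_{s_0}^s\big(1+(N^{1+\kappa}(t-\tau))^{-3/4}\big)\,d\tau\leq5N^{-1-\kappa}.
\]
This proves the lemma.
\end{proof}

We can now estimate the transfer of energy between frequencies. Let $Y_r=1+\sup_t\|u(t)\|_{r,\infty}$.

\begin{proposition}\label{gain}
Let $r\geq2$, $m\geq0$ and $\Lambda\geq1$. Assume that $\|u_{\geq N}(t)\|_{6r,2}\leq\Lambda N^{-m}$ for all $N$ and $t$. Then, for all $N$ and $t$,
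\[
\|u_{\geq N}(t)\|_{2r,2}\leq CY_{6r}^{3/2}\Lambda N^{-m-\kappa/4}.
\]
\end{proposition}

\begin{proof}
Write $Y=Y_{6r}$, $\eps=\kappa/10$ and $\mu_N=\min(1,\Lambda N^{-m})$. By (\ref{g}), H\"older's inequality and Lemma \ref{sup}, we have for $s\leq t$
\begin{equation}\label{bounds}
\|g_N(t)\|_{3r,2}\leq CNY\mu_N,\qquad\|S_{s,t}u_N(s)\|_{3r,\infty}\leq CN^\eps Y\mu_N.
\end{equation}

Consider the trilinear form
\[
\beta_N(z_1,z_2,z_3)=\langle z_1\cdot\nabla z_2,\Delta_N^2z_3\rangle+\langle z_1\cdot\nabla z_3,\Delta_N^2z_2\rangle=\langle[\Delta_N^2,z_1\cdot\nabla]z_2,z_3\rangle.
\]
In the energy identity for $u_N$, we drop the viscous term and use the smoothness of the data. This gives
\begin{equation}\label{flux}
\|u_N(t)\|_2^2\leq O(N^{-\infty})+\sum_{\text{blocks},\ K\geq N/4}\Big|\int_0^tF(\tau)\,d\tau\Big|,\qquad F=\beta_N(u_{N_1},u_{N_2},u_{N_3}).
\end{equation}
The expansion into blocks is valid for weak solutions, because $u\mapsto\langle Q(u,u),\Delta_N^2u\rangle$ is continuous on $\HH^0$ and bounded on bounded sets.

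If $z_j$ has frequency $N_j$ and $\sum1/q_j\leq1$, then
\begin{equation}\label{trilinear}
|\beta_N(z_1,z_2,z_3)|\leq CM\|z_1\|_{q_1}\|z_2\|_{q_2}\|z_3\|_{q_3}.
\end{equation}
For $M=N_2$ this is clear from the commutator form, in which the derivative falls on $z_2$. The case $M=N_3$ is symmetric. For $M=N_1$, let $\omega_N=N^3\omega(N\,\cdot)$ be the kernel of $\Delta_N^2$ on $\R^3$. Since $z_1$ is divergence free,
\[
[\Delta_N^2,z_1\cdot\nabla]z_2(x)=\int\nabla\omega_N(y)\cdot\big(z_1(x-y)-z_1(x)\big)\,z_2(x-y)\,dy,
\]
and we use $\int|y||\nabla\omega_N|\,dy\leq C$ and $\|\nabla z_1\|_{q_1}\leq CM\|z_1\|_{q_1}$.

Fix a block, and put
\[
\Theta=Y^3\Lambda^2K^{3\eps-2m},\qquad\ell=K^{\eps-1-\kappa}M^{-2}.
\]
Two of the $N_j$ are at least $K/8$. So (\ref{bounds}) with $s=t$ and (\ref{trilinear}) give $|F(t)|_r\leq CM\Theta$.

For $t\geq\ell$, let $\bar F(t)$ be obtained from $F(t)$ by replacing each $u_{N_j}(t)$ with $\bar u_j=S_{t-\ell,t}u_{N_j}(t-\ell)$. By (\ref{Duhamel}) and (\ref{bounds}),
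\[
\|u_{N_j}(t)-\bar u_j\|_{3r,2}\leq C\ell KY\mu_{N_j}.
\]
We replace the three arguments one at a time. In (\ref{trilinear}) we put the difference in $L^2$ and the other two factors in $L^\infty$. This yields
\[
|F(t)-\bar F(t)|_r\leq CM\ell K\Theta.
\]
In Fourier variables, $\bar F(t)$ is a sum over $O(K^6)$ triads. Each term is a deterministic linear functional of norm $O(K)$, applied to the image under $\bigotimes_jU_{t-\ell,t}(k_j)$ of a bounded $\mathcal{F}_{t-\ell}$-measurable vector in $\bigotimes_jE_{k_j}$. By (\ref{isolated}) and Proposition \ref{mixing} with $L=M$,
\[
\big|\E[\bar F(t)\,|\,\G^K_{t-\ell}]\big|_r\leq CK^7|\zeta_K|_r=O(K^{-\infty}).
\]

Lemma \ref{averaging} therefore applies with $y=CM\Theta$ and $y'=CM\ell K\Theta$. Since $\kappa<1$,
\[
\Big|\int_0^tF\,d\tau\Big|_r\leq C\big(M\ell^{1/2}+M\ell K\big)\Theta=C\big(K^{(\eps-1-\kappa)/2}+M^{-1}K^{\eps-\kappa}\big)\Theta\leq CK^{\eps-\kappa}\Theta.
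\]
We sum over the blocks in (\ref{flux}), using $\log2K\leq CK^\eps$, and find
\[
\|u_N(t)\|_{2r,2}^2\leq CY^3\Lambda^2N^{-2m-\kappa/2}.
\]
Taking square roots and summing over the dyadic frequencies completes the proof.
\end{proof}

The following is our main result. The case $\nu=0$ is that of the Euler equations.

\begin{theorem}\label{Euler}
Let $\frac14<H<\frac13$, $T>0$ and $\nu\geq0$. Assume that
\begin{enumerate}
\item the coefficients $A_l^j$ satisfy Condition \ref{cond};
\item $u_0\in\HH^\infty$ and $f\in C([0,T];\HH^\infty)$ are deterministic.
\end{enumerate}
Then equation (\ref{main}) with $\x=\mathbf{B}$ almost surely has a unique smooth solution $u^\nu$ on $[0,T]$, and for all finite $m$ and $r\geq2$,
\begin{equation}\label{moments}
\sup_{\nu\geq0}\E\sup_{t\leq T}\|u^\nu(t)\|_{\HH^m}^r<\infty.
\end{equation}
Furthermore, let $u$ be an adapted weak solution whose energy is bounded by a deterministic constant, and suppose that $\sup_t\E\|u(t)\|_\infty^r<\infty$ for every $r$. Then $u=u^\nu$ almost surely.
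\end{theorem}

\begin{proof}
First let $u$ be a Galerkin approximation, so that $Y=Y_{6r}$ is finite. We bound it independently of $R$ and $\nu$. By the energy bound, Proposition \ref{gain} applies with $m=0$. It gives $\|u_N(t)\|_{2r,2}\leq CY^{3/2}N^{-\kappa/4}$, and hence
\[
\|u_N(t)\|_{6r,2}\leq\mathcal{E}^{2/3}\|u_N(t)\|_{2r,2}^{1/3}\leq CY^{1/2}N^{-\kappa/12}.
\]
By (\ref{g}) we also have $\|g_N(t)\|_{6r,2}\leq CNY$. Lemma \ref{sup}, with $s=t$ and $\eps=\kappa/24$, now shows that
\[
\|u_N(t)\|_{6r,\infty}\leq CN^{-\kappa/24}Y.
\]
We use this for $N>N_0$, and $\|u_N\|_\infty\leq CN^{3/2}\mathcal{E}$ for $N\leq N_0$. Then
\[
Y\leq CN_0^{3/2}+CN_0^{-\kappa/24}Y.
\]
For a sufficiently large $N_0$ the last term can be absorbed. Thus $Y_r\leq C_r$ for every $r$.

We can now iterate Proposition \ref{gain}, starting from $m=0$. Each step gains $\kappa/4$ derivatives and is available for all moments. So $\sup_t\|u_{\geq N}(t)\|_{r,2}=O(N^{-\infty})$ for every $r$, and by (\ref{g}) the same is true of $g_N$. Since
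\[
\sup_t\|u_N(t)\|_2\leq\|\Delta_Nu_0\|_2+\int_0^T\|g_N\|_2\,dt,
\]
the bound (\ref{moments}) holds for the Galerkin approximations, uniformly in $R$.

By Fatou's lemma, $\liminf_{R\to\infty}\sup_t\|u^R(t)\|_{\HH^m}$ satisfies the same moment bounds. By Proposition \ref{local}, it dominates the $\HH^m$ norm of the maximal smooth solution. That solution therefore exists on $[0,T]$ and satisfies (\ref{moments}).

For a weak solution as in the statement, all $Y_r$ are finite by assumption. The same iteration shows that it is almost surely smooth, and so it equals $u^\nu$.
\end{proof}

Since $T$ is arbitrary, the solution is global when $f$ is given on $[0,\infty)$. As in \cite{CF}, continuity of the solution map now gives limit and support theorems. The passage from a random to a deterministic regularizing signal in the last assertion below follows an idea of \cite{FHLN}.

\begin{corollary}
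Under the assumptions of Theorem \ref{Euler}, the following hold, with solutions regarded as elements of $C([0,T];\HH^\infty)$.
\begin{enumerate}
\item Almost surely, $u^\nu\to u^0$ as $\nu\to0$.
\item The classical solutions driven by piecewise linear interpolations of $B$ exist on $[0,T]$ with probability tending to one, and converge in probability to $u^\nu$.
\item The support of the law of $u^\nu$ is the closure of the set of smooth solutions on $[0,T]$, with the same data, which are driven by Lipschitz paths.
\item The rough paths for which the smooth solution exists on $[0,T]$ form an open dense subset of $\mathcal{C}^p[0,T]$. In particular, this subset contains the signatures of Lipschitz paths of arbitrarily small $p$-variation.
\end{enumerate}
\end{corollary}

\begin{proof}
The set in the last assertion is open by Proposition \ref{local}, and has probability one by Theorem \ref{Euler}. It is dense because $\mathbf{B}$ has full support, and the signatures of Lipschitz paths are dense in it. The other assertions follow from Theorem \ref{ULT} and the continuity statement of Proposition \ref{local}.
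\end{proof}

\begin{remark}
Some condition on the coefficients is necessary. If $A_l^j=V_l^jI$, then $U_t$ is a translation, and for $\nu=0$ and $f=0$ equation (\ref{transformed}) is the deterministic Euler equation. The datum of \cite{ABC} then blows up for every signal. By Remark \ref{example}, an arbitrarily small change of the coefficients removes this singularity almost surely.
\end{remark}

\begin{remark}
The restriction $H>\frac14$ comes from the construction of the lift $\mathbf{B}$. We do not claim that $H<\frac13$ is optimal. The noise acts on frequency $N$ in time $N^{-1/H}$, while at bounded energy the nonlinearity can act in time $N^{-5/2}$. This suggests that the natural range is $H<\frac25$. We leave open the case $\frac13\leq H<\frac25$, and also whether the null set in Theorem \ref{Euler} can be chosen independently of the data when $\nu=0$.
\end{remark}

\end{document}
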